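\documentclass[10pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\piv}{piv}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hh}{\mathcal{H}}
\newcommand{\dd}{\mathcal{D}}
\newcommand{\uu}{\mathcal{U}}
\newcommand{\fa}{\mathbf{a}}

\title{Contractive transport maps for spin systems\\ up to the critical temperature}
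\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Caffarelli's theorem realizes every strongly log-concave measure as the image of a Gaussian under a contraction, which explains at once many consequences of positive curvature. We prove an analogue for discrete spin systems. A Markov random field on $n$ sites with bounded degrees, marginals bounded below and summable influences is exactly the image of a product measure with $O(n)$ coordinates under a map that is $1$-Lipschitz for the Hamming distance. The map transfers convex Sobolev, Gaussian isoperimetric and metric-valued Poincar\'e inequalities with dimension-free constants. For the Ising model it exists precisely above the critical temperature, both on $\Z^d$ and on the class of graphs of given maximum degree. For finite range potentials on $\Z^d$, its existence in all volumes is equivalent to complete analyticity.
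\end{abstract}

\tableofcontents

\section{Introduction}

Let $G=(V,E)$ be a graph with $n$ sites, $Q$ a finite set of spins and $m$ a Gibbs measure with support $\Omega\subset Q^V$. Write $\E_v$ for the conditional expectation given all spins except the one at $v$, so that $L=\sum_v(\E_v-\mathrm{Id})$ generates the heat-bath Glauber dynamics. At high temperature, $m$ is expected to behave like a product measure. This is usually made precise through functional inequalities whose constants do not depend on $n$, such as the convex Sobolev inequalities
\begin{equation}\label{eq:csi}
\hh^\phi(f)\coloneqq\E_m[\phi(f)]-\phi(\E_m f)\le \Lambda\,\mathcal E(f,\phi'(f)),
\qquad \mathcal E(f,g)\coloneqq-\E_m[f\,Lg].
\end{equation}
Here we establish a direct geometric comparison between $m$ and a product measure, from which such inequalities follow.

\paragraph*{Curvature and contractive couplings}
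On $\R^n$, the corresponding inequalities are consequences of a positive lower bound on the Ricci curvature. Discrete substitutes include Ollivier's coarse curvature \cite{Oll09} and the entropic curvature of Erbar and Maas \cite{EM12}. Conforti \cite{Con22} derived \eqref{eq:csi} from contractive couplings for several models, and Pedrotti \cite{Ped23} showed that the same couplings bound the entropic curvature from below. For the Ising model on $\Z^d$, both results assume $2d(1-e^{-2\beta})e^{4d\beta}\le1$. Positive coarse curvature together with non-negative sectional curvature is now known to imply the modified log-Sobolev inequality \cite{Mun23,CMS24}. However, the various discrete curvatures can have opposite signs \cite{KLMP24}, and each comes with its own list of consequences.

\paragraph*{Contractive transport maps}
In the Euclidean setting, a single theorem accounts for much of that list. If $U$ is convex and $\gamma_n$ is the standard Gaussian measure, then the probability measure proportional to $e^{-U}\gamma_n$ is the image of $\gamma_n$ under a $1$-Lipschitz map \cite{Caf00}. Every inequality that is stable under contractions is therefore inherited from the Gaussian. One may also allow a source of larger dimension, as for the Brownian transport map \cite{MS24}.

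Few discrete results of this type are available. The closest to ours is due to L\'opez-Rivera and Shenfeld \cite{LS24}, who construct a contraction from a Poisson process onto any ultra-log-concave law on $\mathbb N$; the target there is one-dimensional. Benjamini, Cohen and Shinkar \cite{BCS16} give a bi-Lipschitz bijection from the cube onto a Hamming ball. High temperature Gibbs measures are known to be finitary factors of i.i.d.\ fields \cite{BS99,Spi20}, and such codings transfer Gaussian concentration \cite{CGT26}. They control the effect of changing one input only in probability: for rare inputs, the change may reach arbitrarily many spins. Truncating the coding changes the law, since the Ising model has non-zero correlations at all distances. The difficulty is thus to produce these correlations exactly while keeping a Lipschitz bound at \emph{every} input.

\paragraph*{Our contribution and organization of the paper}
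The following statement collects the main cases of our result.

\begin{theorem}[Cf. Sections \ref{sec:main} and \ref{sec:appl}]\label{thm:intro}
In each case below there are an integer $N$, independent of $n$, and a map $T\colon[0,1]^{Nn}\to\Omega$ that sends Lebesgue measure to $m$, such that an arbitrary change of one coordinate of the input changes at most one spin of the output.
\begin{itemize}
\item The ferromagnetic Ising model with bounded external fields on a finite subset of $\Z^d$, $d\ge2$, for every $\beta<\beta_c(d)$.
\item The Ising model with bounded external fields and couplings in $[-\beta,\beta]$ on a graph of maximum degree $\Delta$, whenever $(\Delta-1)\tanh\beta<1$.
\item Markov random fields with bounded degrees and marginals bounded below that satisfy Dobrushin's condition with a fixed margin.
\item The hardcore model with fugacity $\beta$, on a graph of maximum degree $\Delta$ if $(\Delta-2)\beta<1$, and on a finite subset of $\Z^d$ if $\beta$ is below the uniqueness threshold of the $2d$-regular tree.
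\end{itemize}
In the first two cases the range of $\beta$ is optimal.
\end{theorem}

To our knowledge, such a map was not previously known for the Ising model on $\Z^d$ at any fixed $\beta>0$, even with a larger dimension-free Lipschitz constant. The paper is organized as follows.
\begin{itemize}
\item Section \ref{sec:main} states the general theorem and shows how functional inequalities pass through $T$.
\item Section \ref{sec:poly} represents $m$ by a local sampler together with small long range corrections, supported on random \emph{disjoint} sets.
\item Section \ref{sec:map} constructs $T$. It samples the spins one after another, like the Knothe--Rosenblatt map, but arranges that a perturbation travels along a single path and never splits.
\item Section \ref{sec:appl} proves Theorem \ref{thm:intro}, characterizes complete analyticity and discusses what remains open.
\end{itemize}

\section{Preliminaries and main theorem}\label{sec:main}

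We write $d$ for the graph distance on $V$, $d_H$ for the Hamming distance on any product set, and $\|\cdot\|$ for the $\ell^1$ norm on $\R^Q$, where $|Q|\ge2$. The point mass at $c\in Q$ is $\delta_c\in\R^Q$. A vector is \emph{centered} if its entries sum to zero.

A \emph{pinning} $\sigma$ assigns spins to some of the sites. We denote by $m_v^\sigma\in\R^Q$ the law of the spin at $v$ given $\sigma$. The pinning $(\sigma,w\leftarrow c)$ assigns in addition the spin $c$ to $w$; if $w$ is already pinned, it equals $\sigma$. For $w\ne v$, the \emph{influence} of $w$ on $v$ is
\[
\Inf(w,v)\coloneqq\frac12\max_{\sigma,c,c'}\big\|m_v^{\sigma,w\leftarrow c}-m_v^{\sigma,w\leftarrow c'}\big\|.
\]

\begin{assumption}\label{ass}
The graph $G$ has maximum degree at most $\Delta$, where $\Delta\ge1$, and $m$ is a measure with support $Q^V$ such that:
\begin{enumerate}
\item the conditional law of a spin given all the others depends only on the neighboring spins;
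\item this conditional law gives mass at least $b>0$ to every element of $Q$;
\item for every $v\in V$,
\begin{equation}\label{eq:chi}
\sum_{w\ne v}\big(\Inf(v,w)+\Inf(w,v)\big)\le\chi .
\end{equation}
\end{enumerate}
\end{assumption}

Bayes' formula and the second condition give $\Inf(w,v)\le\Inf(v,w)/b$. It therefore suffices to bound one of the two sums in \eqref{eq:chi}.

Given $T\colon[0,1]^M\to\Omega$, a coordinate $i$ is \emph{pivotal for $v$ at $\omega$} if some change of $\omega_i$ alone changes $T(\omega)_v$. Let $\piv_v(\omega)$ be the number of such coordinates. It is Lebesgue measurable when $T$ is Borel.

\begin{definition}\label{def}
The measure $m$ is an $(N,\Lambda)$-contraction of a product measure if there are $M\le Nn$ and a Borel map $T\colon[0,1]^M\to\Omega$ such that, for $\omega$ uniformly distributed:
\begin{itemize}
\item[(C1)] $T(\omega)$ has law $m$;
\item[(C2)] $d_H(T(\omega'),T(\omega''))\le d_H(\omega',\omega'')$ for all $\omega',\omega''\in[0,1]^M$;
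\item[(C3)] $\E[\piv_v(\omega)\mid T(\omega)=x]\le\Lambda$ for all $v\in V$ and $x\in\Omega$.
\end{itemize}
\end{definition}

By (C2), $T$ maps each jump of the product dynamics to a single-site move or to no move. Condition (C3) bounds the rate of these moves. Together they replace the chain rule.

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass}, $m$ is an $(N,\Lambda)$-contraction of a product measure, with $N$ and $\Lambda$ depending only on $(\Delta,b,\chi)$.
\end{theorem}

\subsection{Transfer of functional inequalities}

For $x,y\in\Omega$ write $y\sim x$ if $d_H(x,y)=1$, and set $|\nabla f|^2(x)=\sum_{y\sim x}(f(y)-f(x))^2$. Let $\uu$ be the Gaussian isoperimetric profile, that is, the standard normal density composed with the standard normal quantile function. A metric space $(Y,d_Y)$ has \emph{Enflo type $p$ with constant $C$} if, for all $M$ and $F\colon\{-1,1\}^M\to Y$,
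\[
\E\,d_Y(F(\epsilon),F(-\epsilon))^p\le C^p\sum_{i=1}^M\E\,d_Y(F(\epsilon),F(\epsilon^i))^p,
\]
where $\epsilon$ is uniform and $\epsilon^i$ is $\epsilon$ with its $i$-th sign reversed. Banach spaces of Rademacher type $p$ are examples \cite{IHV20}.

\begin{proposition}\label{prop:transfer}
Let $m$ be an $(N,\Lambda)$-contraction of a product measure.
\begin{enumerate}
\item If $\phi\in C^2(\R_{>0})$ has $\phi''>0$ and $1/\phi''$ concave, then for all $f\colon\Omega\to\R_{>0}$
\[
\hh^\phi(f)\le\Lambda\sum_v\E_m[\phi(f)-\phi(\E_vf)]\le\Lambda\,\mathcal E(f,\phi'(f)).
\]
\item For all $f\colon\Omega\to[0,1]$ we have $\uu(\E_mf)\le\E_m\sqrt{\uu(f)^2+2\Lambda|\nabla f|^2}$.
\item If $Y$ has Enflo type $p$ with constant $C$, then for all $f\colon\Omega\to Y$
\[
\sum_{x,y}m(x)m(y)\,d_Y(f(x),f(y))^p\le C^p\Lambda\sum_xm(x)\sum_{y\sim x}d_Y(f(x),f(y))^p .
\]
\end{enumerate}
\end{proposition}

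\begin{proof}
Put $F=f\circ T$. The configurations obtained by varying $\omega_i$ alone are pairwise at distance at most one. Hence they all coincide, or they agree outside a single site $v$. In the latter case $i$ is pivotal for $v$, whatever the value of $\omega_i$.

1. Under a product measure, the $\phi$-entropy is at most the sum of the expected one-coordinate $\phi$-entropies \cite{LO00}. The $\phi$-entropy of a random variable $Y$ is at most $\E B(Y,t)$ for every constant $t>0$, where $B(s,t)=\phi(s)-\phi(t)-\phi'(t)(s-t)\ge0$. When $i$ is pivotal for $v$, choose $t=(\E_vf)\circ T$, which is constant in $\omega_i$. This gives
\[
\hh^\phi(f)\le\sum_v\E\big[\piv_v\cdot B(f,\E_vf)\circ T\big]\le\Lambda\sum_v\E_mB(f,\E_vf),
\]
which is the first inequality. The second follows from $\phi(f)-\phi(\E_vf)\le\phi'(f)(f-\E_vf)$.

2. Every product measure satisfies $\uu(\E F)\le\E\sqrt{\uu(F)^2+2\sum_i\Var_iF}$, where $\Var_i$ is the variance in the $i$-th coordinate \cite{BG99}. Bounding $\Var_iF(\omega)$ by the mean square deviation from $F(\omega)$ and using (C3), we get $\E[\sum_i\Var_iF\mid T=x]\le\Lambda|\nabla f|^2(x)$. We conclude by Jensen's inequality, conditionally on $T$.

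3. Take independent inputs $\omega,\omega'$, and let the sign $\epsilon_i$ select between $\omega_i$ and $\omega_i'$. Apply the Enflo inequality to the resulting function of $\epsilon$, average over $(\omega,\omega')$, and use (C3).
\end{proof}

\begin{remark}[Comparison with earlier inequalities]
For the relative entropy, the first statement is known in this regime \cite{CLV21}. Isoperimetry for Gibbs measures on lattices goes back to \cite{Zeg01}. Recently, \cite{CCZ26} obtained isoperimetric inequalities by curvature methods under a Dobrushin-type condition, for instance for zero-field Ising models whose interaction matrix has bounded row sums and operator norm less than one. That result needs no degree bound. For a ferromagnet on a $\Delta$-regular graph its condition reads $\beta\Delta<1$, whereas we reach $(\Delta-1)\tanh\beta<1$.
\end{remark}

\section{A polymer representation of the Gibbs measure}\label{sec:poly}

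Assumption \ref{ass} is in force throughout this section and the next. Recursions for marginals over spheres are familiar from perfect sampling \cite{AJ22}. The idea of expanding a recursion around a local approximation also appears in the exact marginal sampler of \cite{PMS26}; see also \cite{ELS26}. The regrouping in Section \ref{sec:switch} uses the standard Mayer expansion into polymers, cf.\ \cite{KP86}.

\subsection{Expansion of the marginals}

Set $R=\lceil8\cdot10^4(\chi+1)\rceil$ and $K=(\Delta+1)^R$, so that balls of radius $R$ have at most $K$ sites. A \emph{link} is a pair $e=\{u,v\}$ with $1\le d(u,v)\le R$. We give it the weight
\[
p_e=p_{uv}\coloneqq\frac{\Inf(u,v)+\Inf(v,u)+1/K}{100(\chi+1)} .
\]
Then
\begin{equation}\label{eq:p}
\sum_vp_{uv}\le\frac1{100},\qquad p_e\ge p_*\coloneqq\frac1{100K(\chi+1)},\qquad\frac{\Inf(u,v)+1/K}{R}\le\frac{p_{uv}}{800}.
\end{equation}
For a non-empty $S\subset V$ that is connected by links, let $\tau(S)$ be the sum of $\prod_{e\in\mathsf t}p_e$ over all trees $\mathsf t$ of links with vertex set $S$. In particular $\tau(\{v\})=1$. Finally, put
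\[
\zeta=\frac1{16K^2},\qquad\eta=\frac{b\,p_*^2\,\zeta}{2\cdot10^4}.
\]

A \emph{diagram} is a finite rooted tree whose nodes are labeled by sites, subject to one rule: the children of a node labeled $v$ have distinct labels, all on one sphere $\{w:d(v,w)=\rho\}$ with $1\le\rho\le R$. Let $\dd_v$ be the set of diagrams whose root is labeled $v$. A diagram $a$ has $|a|$ nodes, of which $\ell(a)$ are leaves, that is, have no children. A node with exactly one child is \emph{unary}. Define
\[
\wt(a)=\eta^{\ell(a)}\prod_{\text{unary nodes}}\frac{p_{uw}}{800},
\]
where $u$ and $w$ are the labels of the node and of its child. A \emph{$k$-family} is a set $\fa$ of diagrams with distinct root labels, each having more than $k$ nodes. Its \emph{support} is the set of all labels occurring in it. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:count}
Let $k\ge1$. For every $v\in V$ we have $\sum_{a\in\dd_v}\wt(a)\le2\zeta$ and $\sum_{a\in\dd_v,|a|>k}\wt(a)\le2^{-k}$. For every non-empty $S$ connected by links,
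\begin{equation}\label{eq:count}
\sum_{\substack{k\text{-families }\fa\\ \text{with support }S}}\ \prod_{a\in\fa}\frac{2\wt(a)}b\le2^{-k}\,8^{-|S|}\,\tau(S).
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:exp}
There are centered vectors $g_a(\sigma)\in\R^Q$ such that, for all $v$ and $\sigma$,
\[
m_v^\sigma=\bar m_v^\sigma+\sum_{a\in\dd_v}g_a(\sigma),\qquad\|g_a(\sigma)\|\le\wt(a),
\]
where $\bar m_v^\sigma$ is a probability vector. For some integer $R'\ge R$ depending only on $(\Delta,b,\chi)$, the vector $\bar m_v^\sigma$ depends only on the restriction of $\sigma$ to the sites within distance $R'$ of $v$, and $g_a(\sigma)$ only on its restriction to the sites within distance $R'$ of a label of $a$.
\end{lemma}

\begin{proof}
\emph{Local approximation.} Let $D=\lceil4K(\chi+1)/\eta\rceil$ and $R'=R+D$. For $1\le\rho\le D$, extend $\sigma$ by giving a fixed spin to all free sites at distance $\rho$ from $v$. By the Markov property, the resulting marginal at $v$ depends only on $\sigma$ in the ball of radius $\rho$. Changing the spins on the sphere one at a time shows that this marginal is within $2\sum_{d(v,w)=\rho}\Inf(w,v)$ of $m_v^\sigma$. Let $\bar m_v^\sigma$ be the average of these $D$ marginals. Then
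\begin{equation}\label{eq:mbar}
\|\bar m_v^\sigma-m_v^\sigma\|\le\frac{2\chi}D\le\frac{\eta}{2K}.
\end{equation}

\emph{The recursion.} Enumerate the sphere of radius $\rho$ around $v$ as $w_1,\dots,w_l$. For $c\in Q^l$, let $\sigma c$ be $\sigma$ followed by $w_j\leftarrow c_j$ for all $j$, and define $\sigma c_{<i}$ and $\sigma c_{\le i}$ in the same way. For an array of vectors $z=(z_w^\sigma)$, set
\[
\Phi(z)_v^\sigma=\frac1R\sum_{\rho=1}^R\ \sum_{c\in Q^l}m_v^{\sigma c}\prod_{i=1}^lz_{w_i}^{\sigma c_{<i}}(c_i).
\]
The coefficients $m_v^{\sigma c}$ depend only on $\sigma$ within distance $R$ of $v$, and $\Phi(m)=m$ by the chain rule. Expanding the product, we find that $z=m-\bar m$ solves
\begin{equation}\label{eq:fix}
z_v=\big(\Phi(\bar m)_v-\bar m_v\big)+\sum_J\Phi_{v,J}\big((z_w)_{w\in J}\big).
\end{equation}
Here $z_w$ denotes the function $\sigma\mapsto z_w^\sigma$, and $J$ ranges over the non-empty subsets of the spheres of radii $1,\dots,R$ around $v$. The multilinear term $\Phi_{v,J}$ has a factor $z$ at each site of $J$ and a factor $\bar m$ at each other site of that sphere.

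We estimate these terms for centered $z$, writing $\|z_w\|$ for the maximum over pinnings. Summing over $c_l,c_{l-1},\dots,c_1$ in this order shows that $\Phi_{v,J}$ is centered, with norm at most $\prod_{w\in J}\|z_w\|$. Replacing the factors $\bar m$ by $m$ one at a time and using \eqref{eq:mbar}, we get $\|\Phi(\bar m)_v-\bar m_v\|\le\eta$.

For $J=\{w_i\}$ we need a better bound. By the same replacement, the sum over $c_{i+1},\dots,c_l$ is within $\eta/2$ of $m_v^{\sigma c_{\le i}}$. As $c_i$ varies, the latter vector ranges over a set of diameter at most $2\Inf(w_i,v)$. Since $z$ is centered, \eqref{eq:p} yields
\[
\|\Phi_{v,\{w\}}(z_w)\|\le\frac{\Inf(w,v)+\eta}{R}\,\|z_w\|\le\frac{p_{vw}}{800}\,\|z_w\|.
\]

\emph{Iteration.} If $a$ is a single node labeled $v$, set $g_a=\Phi(\bar m)_v-\bar m_v$. If its root is labeled $v$ and carries the subdiagrams $(a_w)_{w\in J}$, set $g_a=\Phi_{v,J}((g_{a_w})_{w\in J})$. Centering, locality and the bound by $\wt(a)$ follow by induction.

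By Lemma \ref{lem:count}, the series $\sum_{a\in\dd_v}g_a$ converge absolutely and have norm at most $2\zeta$. By multilinearity they solve \eqref{eq:fix}. On centered arrays with $\max_w\|z_w\|\le2\zeta$, the right-hand side of \eqref{eq:fix} has Lipschitz constant at most
\[
\frac1{800}+\sum_{j\ge2}jK^j(2\zeta)^{j-1}\le\frac1{800}+\sum_{j\ge2}j\,8^{1-j}<1 .
\]
The solution in this set is therefore unique, and it equals $m-\bar m$.
\end{proof}

\subsection{Switches and polymers}\label{sec:switch}

Fix an integer $k$ with $2^{-k}\le b/2$, to be specified in Section \ref{sec:map}, and put
\[
r=kR+R',\qquad K'=(\Delta+1)^{R'},\qquad K''=(\Delta+1)^r .
\]
By greedy coloring, partition $V$ into at most $K''$ \emph{classes} so that distinct sites of one class are at distance greater than $r$. Order the sites class by class. For $x\in Q^V$, let $x_{<v}$ be the pinning given by $x$ on the sites preceding $v$, and define
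\[
q_v(x)=\bar m_v^{x_{<v}}+\sum_{a\in\dd_v,\ |a|\le k}g_a(x_{<v}).
\]
By Lemmas \ref{lem:count} and \ref{lem:exp}, this is a probability vector with entries at least $b/2$. It depends only on the spins $x_w$ with $w<v$ and $d(v,w)\le r$, and all these sites lie in classes earlier than that of $v$. The chain rule gives
\begin{equation}\label{eq:chain}
m(x)=\prod_vq_v(x)(x_v)\prod_v\Big(1+\sum_{a\in\dd_v,\ |a|>k}f_a(x)\Big),\qquad f_a(x)\coloneqq\frac{g_a(x_{<v})(x_v)}{q_v(x)(x_v)},
\end{equation}
with $|f_a|\le2\wt(a)/b$. The corrections $f_a$ overlap without bound. We now replace them by corrections with disjoint supports.

Attach to each site a \emph{loop} $e$, with $p_e=1/100$. Every link and every loop carries a \emph{switch} $t_e\in[0,1]$. Define three continuous functions of $t_e$, affine on the intervals where they are not specified:
\begin{itemize}
\item $\alpha_e=1$ on $[0,p_e]$ and $\alpha_e=0$ on $[2p_e,1]$;
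\item if $u$ is the earlier endpoint of a link $e$, or the site of a loop $e$, then $\bar\alpha_{e,u}=0$ on $[0,3p_e]$ and $\bar\alpha_{e,u}=1$ on $[4p_e,1]$;
\item if $u$ is the later endpoint of a link $e$, then $\bar\alpha_{e,u}=0$ on $[0,5p_e]$ and $\bar\alpha_{e,u}=1$ on $[6p_e,1]$.
\end{itemize}
A \emph{polymer} $\gamma$ consists of a tree of links on a set $S_\gamma\subset V$, together with the loop at one site of $S_\gamma$, called its \emph{root}. Set
\[
A_\gamma(t)=\prod_{e\in\gamma}\alpha_e(t_e)\prod_{u\in S_\gamma}\ \prod_{e\ni u,\ e\notin\gamma}\bar\alpha_{e,u}(t_e)\in[0,1],
\]
where $e$ ranges over links and loops. We call $\gamma$ \emph{active} at $t$ if $A_\gamma(t)>0$.

\begin{lemma}\label{lem:switch}
Suppose that $t$ and $t'$ differ in at most one switch, by at most $\delta<p_*$. Then the polymers that are active at $t$ or at $t'$ have pairwise disjoint vertex sets. Moreover, $A_\gamma(t)\ne A_\gamma(t')$ for at most one $\gamma$, and the difference is at most $\delta/p_*$.
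\end{lemma}

\begin{proof}
If two distinct polymers share a site, then by connectedness some shared site $u$ is incident to a link or loop $e$ that belongs to exactly one of them. Activity of that one requires the switch to be below $2p_e$, and activity of the other requires it to be above $3p_e$. This is impossible because $|t_e-t_e'|<p_e$.

The three intervals on which the functions of $t_e$ vary are at distance at least $p_e$ from each other. So at most one of these functions changes, by at most $\delta/p_*$. All polymers in which that function appears contain a common site, and the first part shows that at most one of them is active.
\end{proof}

\begin{proposition}\label{prop:poly}
There are functions $h_\gamma\colon Q^V\to\R$ with $|h_\gamma|\le100\cdot2^{-k-|S_\gamma|}$ such that
\begin{equation}\label{eq:rep}
m(x)=\prod_vq_v(x)(x_v)\int\prod_\gamma\big(1+A_\gamma(t)h_\gamma(x)\big)\,dt .
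\end{equation}
If $\gamma$ has root $v$, then $h_\gamma$ depends only on $x_{\le v}$, and the vector
\[
H_\gamma(x)(c)\coloneqq q_v(x)(c)\,h_\gamma(x_{<v},c),\qquad c\in Q,
\]
is centered. This vector depends only on the spins $x_w$, $w<v$, for which either $d(w,S_\gamma)\le R'$, or $d(w,S_\gamma)\le r$ and $w$ lies in an earlier class than $v$.
\end{proposition}

\begin{proof}
For a link $e=\{u,v\}$ with $u<v$ we have $\bar\alpha_{e,u}\bar\alpha_{e,v}=\bar\alpha_{e,v}$. Hence
\[
\int\bar\alpha_{e,u}\bar\alpha_{e,v}=\kappa_e\int\bar\alpha_{e,u}\int\bar\alpha_{e,v},\qquad\kappa_e\coloneqq\big(1-\tfrac72p_e\big)^{-1}.
\]
Let $\kappa(W)$ be the product of $\kappa_e$ over the links contained in $W$, and put $\pi_\gamma=\kappa(S_\gamma)^{-1}\int A_\gamma\,dt$. Two disjoint polymers share only the switches of the links between them. Thus, for a set $\Gamma$ of disjoint polymers,
\begin{equation}\label{eq:corr}
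\int\prod_{\gamma\in\Gamma}A_\gamma\,dt=\kappa\Big(\bigcup_{\gamma\in\Gamma}S_\gamma\Big)\prod_{\gamma\in\Gamma}\pi_\gamma .
\end{equation}
In $\int A_\gamma\,dt$, each $e\in\gamma$ contributes a factor at least $p_e$, and each other $e$ touching $S_\gamma$ a factor at least $1-6p_e$. The weights at a site, including its loop, sum to at most $1/50$. Therefore the sum $\pi_{S,v}$ of $\pi_\gamma$ over the polymers with vertex set $S$ and root $v$ satisfies
\begin{equation}\label{eq:pi}
\pi_{S,v}\ge\tfrac1{100}\,2^{-|S|}\,\tau(S).
\end{equation}

Next, expand the second product in \eqref{eq:chain} as an absolutely convergent sum over $k$-families $\fa$. Multiply the term of a family with support $W$ by
\[
1=\kappa(W)\sum_{\mathcal L}\prod_{e\in\mathcal L}\big(-\tfrac72p_e\big),
\]
where $\mathcal L$ ranges over the sets of links contained in $W$. Join two sites if they are labels of the same diagram of $\fa$ or the endpoints of a link in $\mathcal L$. This decomposes $(\fa,\mathcal L)$ uniquely into connected pairs with disjoint supports, and every collection of such pairs arises in this way. Define
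\[
\Psi_{S,v}(x)=\sum\ \prod_{a\in\fa}f_a(x)\prod_{e\in\mathcal L}\big(-\tfrac72p_e\big),
\]
where the sum is over the connected pairs with support $S$ whose last root label is $v$. Any such $S$ is connected by links. The second product in \eqref{eq:chain} then equals
\begin{equation}\label{eq:gas}
\sum_{\{(S_i,v_i)\}}\kappa\Big(\bigcup_iS_i\Big)\prod_i\Psi_{S_i,v_i}(x),
\end{equation}
the sum being over collections of pairwise disjoint rooted sets.

For a polymer $\gamma$ with vertex set $S$ and root $v$, set $h_\gamma=\Psi_{S,v}/\pi_{S,v}$. Expand the integrand in \eqref{eq:rep}. Terms with overlapping polymers vanish by Lemma \ref{lem:switch}, and \eqref{eq:corr} turns the remaining ones into \eqref{eq:gas}. This proves \eqref{eq:rep}. Since $\prod_{e\subset S}(1+\frac72p_e)\le2^{|S|}$, inequality \eqref{eq:count} gives $|\Psi_{S,v}|\le2^{-k}4^{-|S|}\tau(S)$. The bound on $h_\gamma$ follows from \eqref{eq:pi}.

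Finally, each term of $H_\gamma$ is a constant times a centered vector $g_a(x_{<v})$, times factors $f_{a'}(x)$ with roots $u<v$ in $S$. All the diagrams involved have their labels in $S$. A spin $x_w$ with $d(w,S)>R'$ can therefore enter only through a denominator $q_u$. In that case $d(w,u)\le r$ and $w$ lies in an earlier class than $u$, hence in an earlier class than $v$.
\end{proof}

\section{Construction of the contraction}\label{sec:map}

Proposition \ref{prop:poly} suggests sampling the switches first and then the spins in order. But if a later site looks at the spin $x_w$, a change of $x_w$ may change two outputs. To prevent this, later sites will look only at auxiliary vectors attached to $w$. These are unbiased copies of $\delta_{x_w}$ that change one at a time, and never at the same time as $x_w$.

\subsection{Gates}

Fix a spin $o\in Q$, and let $\mathcal P$ be the set of probability vectors $P$ with $P(c)\ge b/8$ for all $c\ne o$. For $P\in\mathcal P$, cut $[0,1]$ into consecutive intervals $I_c$ of lengths $P(c)$, in a fixed order beginning with $o$. The intervals are closed on the left and open on the right, except the last one, which is closed. For $s\in I_c$, set
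\[
X(s,P)=c,\qquad Z(s,P)=\begin{cases}2\,\mathrm{dist}(s,\partial I_c)/P(c)&\text{if }c\ne o,\\0&\text{if }c=o,\end{cases}
\]
where $\partial I_c$ consists of the two endpoints of $I_c$. The function $Z$ is a sum of at most $1/b$ tent functions whose widths are bounded below. It is therefore Lipschitz for the distance $|s-s'|+\|P-P'\|$, with a constant $L_0$ depending only on $b$. If $s$ is uniform, then $X$ has law $P$, and given $X=c\ne o$ the variable $Z$ is uniform on $[0,1]$.

Given numbers $\lambda_1,\dots,\lambda_J>0$, we construct functions $\xi_1,\dots,\xi_J$ on $[0,1]$ recursively. Start from $y_1=1$. Given $y_j$, take $0<\theta_j<y_j/4$ so small that $3\theta_j/(y_j-\theta_j)\le\lambda_j$. Let $\xi_j$ equal $1$ on $[0,\theta_j]$, equal $-3\theta_j/(y_j-\theta_j)$ at $2\theta_j$, vanish on $[y_j,1]$, and be affine in between. Then set $y_{j+1}=\theta_j/2$.

We have $-\lambda_j\le\xi_j\le1$ and $\int_0^1\xi_j=0$. Moreover $\xi_i\xi_j=\xi_j$ for $i<j$, so that
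\begin{equation}\label{eq:unbiased}
\int_0^1\prod_{j\in B}\xi_j(z)\,dz=0\qquad\text{for every non-empty }B\subset\{1,\dots,J\}.
\end{equation}
A \emph{gate} has input $(s,P)$. Its outputs are the spin $X$ and the $J$ \emph{ports}
\[
\psi_j=\delta_X+\xi_j(Z)\,(\delta_o-\delta_X)\in\R^Q .
\]
The entries of $\psi_j$ sum to one, and $\|\psi_j\|\le1+2\lambda_j$.

\begin{lemma}\label{lem:gate}
There is $\epsilon_0>0$, depending only on $b,\lambda_1,\dots,\lambda_J$, with the following property. If the input of a gate moves by $\epsilon\le\epsilon_0$, then at most one of the outputs $X,\psi_1,\dots,\psi_J$ changes. The port $\psi_j$ moves by at most $L_j\epsilon$, where $L_j\ge1$ depends only on $b,\lambda_1,\dots,\lambda_j$.
\end{lemma}

\begin{proof}
Take $\epsilon_0<\theta_J/(2L_0)$. If $X$ changes, then somewhere on the segment between the two inputs $s$ is an endpoint of an interval $I_c$, and $Z=0$ there. So $Z\le\theta_J$ at both inputs, and all ports equal $\delta_o$ at both.

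If $X$ does not change, note that the $\xi_j$ vary only on the intervals $[\theta_j,y_j]$, which are at distance at least $\theta_J/2$ from each other. Hence at most one $\xi_j(Z)$ changes. We can take $L_j=\max\{1,2L_0\,\mathrm{Lip}(\xi_j)\}$.
\end{proof}

\subsection{Definition of the map}

The order in which the constants are chosen matters. Recall that $K'$ does not depend on $k$. First choose $\lambda_1=\dots=\lambda_{K'}$ with $(1+2\lambda_1)^{K'}\le1+b/8$, which fixes $L_1,\dots,L_{K'}$. Next choose $k$ so that
\begin{equation}\label{eq:k}
2^{-k}\le\min\Big\{\frac b{800},\ \frac1{200\max_{1\le j\le K'}L_j},\ \frac1{2K'}\Big\}.
\end{equation}
This fixes $r$ and $K''$. Finally, let $J=K'+3K''$, and for $j>K'$ choose $\lambda_j$ with $(1+2\lambda_j)^{K''}\le1+b/8$.

Place a gate at every site $w$. Among its first $K'$ ports, reserve a \emph{near} port $(w,u)$ for each $u$ with $d(w,u)\le R'$. Among the others, reserve a \emph{far}, a \emph{direct} and a \emph{spare} port $(w,u)$ for each $u$ with $d(w,u)\le r$. Spare ports are used only in Section \ref{sec:hard}.

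A function $F$ of the spins in a set $W$ has the multilinear extension
\[
\widetilde F\big((\psi_w)_{w\in W}\big)=\sum_{x\in Q^W}F(x)\prod_{w\in W}\psi_w(x_w),\qquad\|\widetilde F\|\le\max_x\|F(x)\|\prod_{w\in W}\|\psi_w\|.
\]
We evaluate these extensions at ports, taking for $W$ the sets of sites described in Section \ref{sec:switch}.
\begin{itemize}
\item In $\widetilde q_v$, the spin $x_w$ is replaced by the direct port $(w,v)$.
\item In $\widetilde H_\gamma$, let $u$ be a site of $S_\gamma$ closest to $w$, with ties broken by the order of the sites. The spin $x_w$ is replaced by the near port $(w,u)$ if $d(w,u)\le R'$, and by the far port $(w,u)$ otherwise.
\end{itemize}
Given the switches $t$ and variables $s_v\in[0,1]$, run the gates in order. The gate at $v$ receives the input $(s_v,P_v)$, where
\begin{equation}\label{eq:P}
P_v=\widetilde q_v+\sum_{\gamma\text{ with root }v}A_\gamma(t)\,\widetilde H_\gamma .
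\end{equation}
This uses only ports of earlier gates, and at most one term of the sum is non-zero.

We check that $P_v\in\mathcal P$. Its entries sum to one, because $H_\gamma$ is centered. The product of the direct ports in $\widetilde q_v$ is a signed measure of mass one and norm at most $1+b/8$, so its negative part has mass at most $b/16$. Thus $\widetilde q_v(c)\ge b/2-b/16$. The vector $\widetilde H_\gamma$ involves at most $K'|S_\gamma|$ near ports and $K''|S_\gamma|$ far ports. Consequently
\begin{equation}\label{eq:H}
\|\widetilde H_\gamma\|\le100\cdot2^{-k-|S_\gamma|}(1+b/8)^{2|S_\gamma|}\le100\cdot2^{-k}\le b/8 .
\end{equation}
Hence all entries of $P_v$ are at least $b/4$.

It remains to generate the variables $s_v$ and $t_e$, of which there are at most $(K+1)n$. Set
\[
L_*=4\max_{1\le j\le J}L_j,\qquad\delta=p_*L_*^{-K''}\min\{\epsilon_0,1/2\}.
\]
Choose $N_0$ so large that the density of a sum of $N_0$ independent uniform variables is bounded by $\delta$. Each variable $s_v$ or $t_e$ is obtained from its own block of $N_0$ coordinates of $\omega$, by summing them and applying the distribution function of the sum. These variables are independent and uniform. An arbitrary change of one coordinate of $\omega$ moves just one of them, by at most $\delta$.

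We define $T(\omega)=(X_v)_{v\in V}$ and $N=(K+1)N_0$. All the constants depend only on $(\Delta,b,\chi)$.

\subsection{Proof of Theorem \ref{thm:main}}

Say that the gate at $v$ \emph{reads} the ports appearing in $\widetilde q_v$ and those appearing in $\widetilde H_\gamma$ for an active polymer $\gamma$ with root $v$. We use two facts.
\begin{itemize}
\item[(a)] Every port is read by at most one gate. Indeed, the direct port $(w,u)$ can be read only by the gate at $u$. The near and far ports $(w,u)$ can be read only at the root of an active polymer containing $u$, and there is at most one such polymer. By Lemma \ref{lem:switch}, this remains true if we count the reads at two inputs $\omega,\omega'$ that differ in one coordinate.
\item[(b)] A direct or far port of $w$ is read only in a class later than that of $w$. This follows from the properties of $q_v$ and from Proposition \ref{prop:poly}.
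\end{itemize}

\subparagraph*{Property (C1)}
Fix $t$ and $x$. Conditionally on the earlier gates, $X_v$ has law $P_v$. Given also $X_v=c\ne o$, the variable $Z_v$ is uniform. When $X_v=o$ the formula for the ports does not involve $Z_v$, so we may treat $Z_v$ as uniform in that case too. Therefore
\[
\PP(T=x\mid t)=\int_{[0,1]^V}\prod_vP_v(x_v)\,dz,
\]
where the ports of $w$ are evaluated as $\delta_{x_w}+\xi_j(z_w)(\delta_o-\delta_{x_w})$. By (a), the integrand is a polynomial in the quantities $\xi_j(z_w)$, of degree at most one in each. By \eqref{eq:unbiased}, only its constant term survives. That term is obtained by replacing every port of $w$ by $\delta_{x_w}$. Since each site is the root of at most one active polymer, we obtain
\begin{equation}\label{eq:joint}
\PP(T=x\mid t)=\prod_vq_v(x)(x_v)\prod_\gamma\big(1+A_\gamma(t)h_\gamma(x)\big).
\end{equation}
Integrating over $t$ and applying \eqref{eq:rep} gives $\PP(T=x)=m(x)$.

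\subparagraph*{Property (C2)}
It suffices to change one coordinate of $\omega$. If it belongs to the block of $s_v$, only the gate at $v$ is affected directly. If it belongs to the block of a switch, then by Lemma \ref{lem:switch} at most one $A_\gamma$ changes, and only the gate at the root of $\gamma$ is affected directly. In both cases, by \eqref{eq:H}, the input of this first gate $v_1$ moves by at most $\delta/p_*$.

Suppose that the perturbation has reached a gate $v_i$, whose input moves by $\epsilon\le\epsilon_0$. By Lemma \ref{lem:gate}, at most one of its outputs changes. If this is the spin, or if no port that is read changes, then no later gate is affected, since no gate reads spins. Otherwise a single port $\psi_j$ changes. By (a) it is read by a single gate $v_{i+1}>v_i$, and nothing else in the input of that gate has changed.

By multilinearity and the estimates leading to \eqref{eq:H}, the input of $v_{i+1}$ moves by at most $2L_j\epsilon\le L_*\epsilon/2$. If the port is near, it moves by at most $100\cdot2^{-k}L_j\epsilon\le\epsilon/2$, by \eqref{eq:k}. By (b), fewer than $K''$ steps use a port that is not near. Inductively, every perturbation has size at most $L_*^{K''}\delta/p_*\le\epsilon_0$, so Lemma \ref{lem:gate} applies at every step.

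The change thus travels along one sequence of gates $v_1<\dots<v_l$, and only the spin at $v_l$ can change.

\subparagraph*{Property (C3)}
Condition on $T=x$. By \eqref{eq:joint}, the switches have a density proportional to $\prod_\gamma(1+A_\gamma(t)h_\gamma(x))$, and every factor lies in $[1/2,3/2]$. Only polymers containing an endpoint of a link $e$ involve $t_e$, and at most two of them are active at any $t$. So the conditional density of $t_e$, given $x$ and the other switches, is at most $9$. Call $e$ \emph{open} if $t_e<3p_e$. For every set $\mathcal L$ of links it follows that
\begin{equation}\label{eq:open}
\PP(\text{all links of }\mathcal L\text{ are open}\mid T=x)\le\prod_{e\in\mathcal L}27p_e .
\end{equation}
By \eqref{eq:p}, the sum of $\prod_e27p_e$ over the paths of $j$ links starting from a given site is at most $2^{-j}$.

A coordinate pivotal for $v$ produces a sequence $v_1<\dots<v_l=v$ as above. For $i\ge2$, the gate $v_i$ reads a port $(v_{i-1},u_i)$. If the port is direct, then $u_i=v_i$. Otherwise $v_i$ is joined to $u_i$ by a path in the polymer with root $v_i$. Similarly, either the perturbed variable is $s_{v_1}$, and we put $u_1=v_1$, or it is a switch incident to a site $u_1$ that is joined to $v_1$ by a path in the polymer with root $v_1$. These polymers are active before or after the change. Hence they are disjoint, by Lemma \ref{lem:switch}, and all their links are open at the original input.

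We use \eqref{eq:open} to bound the expected number of such sequences of sites and paths, summing backwards from $v$.
\begin{itemize}
\item If $v_{i-1}$ is in an earlier class than $v_i$, the sum over the path and over $v_{i-1}$ is at most $2K''$. There are at most $K''$ steps of this kind.
\item If they are in the same class, the port is near, by (b). Then $d(v_i,u_i)>r-R'=kR$, so the path has more than $k$ links. The sum is at most $2^{-k}K'\le1/2$.
\item The last path, the perturbed variable and the coordinate within its block contribute at most $2(K+1)N_0$.
\end{itemize}
Each run of steps of the second kind, possibly empty, contributes at most $2$. Thus (C3) holds with
\[
\Lambda=2(K+1)N_0\sum_{j=0}^{K''}2^{j+1}(2K'')^j .
\]
This completes the proof of Theorem \ref{thm:main}.\qed

\section{Applications}\label{sec:appl}

\subsection{Dobrushin's condition}

Let $C_{vw}$ be the largest total variation distance between the conditional laws at $v$ given two configurations that differ only at $w$. If $\max_w\sum_vC_{vw}\le1-\kappa$, then the usual coupling of the heat-bath dynamics contracts the Hamming distance at rate $\kappa$, so its coarse Ricci curvature is at least $\kappa$, cf.\ \cite{Oll09}.

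\begin{corollary}
Suppose that Assumption \ref{ass} holds with \eqref{eq:chi} replaced by the condition that all column sums, or all row sums, of $C$ are at most $1-\kappa$, where $\kappa>0$. Then $m$ is an $(N,\Lambda)$-contraction of a product measure, with constants depending only on $(\Delta,b,\kappa)$.
\end{corollary}

\begin{proof}
This is Dobrushin's comparison argument. Couple the heat-bath dynamics under the pinnings $(\sigma,w\leftarrow c)$ and $(\sigma,w\leftarrow c')$, using an optimal coupling at each update. In a stationary state of the coupled chain, the disagreement probabilities at the free sites satisfy $\pi_v\le C_{vw}+\sum_{u\text{ free}}C_{vu}\pi_u$. Iterating gives $\Inf(w,v)\le\sum_{j\ge1}(C^j)_{vw}$. One of the two sums in \eqref{eq:chi} is therefore at most $1/\kappa$, and Theorem \ref{thm:main} applies.
\end{proof}

\subsection{Ising model}

Let $Q=\{-1,1\}$ and
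\[
m(x)\propto\exp\Big(\sum_{\{u,v\}\in E}J_{uv}x_ux_v+\sum_vh_vx_v\Big),\qquad|J_{uv}|\le\beta,\quad|h_v|\le\bar h .
\]
The first two conditions of Assumption \ref{ass} hold with $b=(1+e^{2(\beta\Delta+\bar h)})^{-1}$.

\begin{theorem}
The measure $m$ is an $(N,\Lambda)$-contraction of a product measure in each of the following cases:
\begin{enumerate}
\item $(\Delta-1)\tanh\beta<1$, with constants depending only on $(\Delta,\beta,\bar h)$;
\item $G$ is a finite subgraph of $\Z^d$, $d\ge2$, with $J\equiv\beta<\beta_c(d)$, with constants depending only on $(d,\beta,\bar h)$.
\end{enumerate}
Conversely, let $J\equiv\beta$ and $h\equiv0$. Properties (C1) and (C2) cannot hold with a fixed $N$ on all $\Delta$-regular graphs if $(\Delta-1)\tanh\beta\ge1$, nor on all boxes of $\Z^d$ if $\beta\ge\beta_c(d)$.
\end{theorem}

\begin{proof}
1. Under any pinning, the signed influence of $v$ on $w$ is the sum of the influences of the root on the copies of $w$ in the self-avoiding walk tree of $v$, and influences on a tree multiply along paths \cite{Wei06,CLV20}. One edge contributes at most $\tanh\beta$ in absolute value. Thus
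\[
\sum_w\Inf(v,w)\le\sum_{j\ge1}\Delta(\Delta-1)^{j-1}(\tanh\beta)^j<\infty .
\]

2. Ding, Song and Sun \cite{DSS23} proved that, in a ferromagnet, the difference between the magnetizations at a site under plus and minus boundary conditions is maximal when the external field vanishes. Taking the single site $w$ as the boundary, and viewing pinnings as infinite fields, we get $\Inf(w,v)\le\langle x_vx_w\rangle$, the zero-field correlation on $G$. By Griffiths' inequality, $\sum_w\langle x_vx_w\rangle$ is at most the susceptibility of the free state on $\Z^d$. This susceptibility is finite if and only if $\beta<\beta_c(d)$ \cite{Sim80,ABF87}.

For the converse, (C2) implies that $\sum_vT(\omega)_v$ has oscillation at most $2$ in each coordinate. The Efron--Stein inequality then gives
\[
\frac1n\sum_{v,w}\langle x_vx_w\rangle=\frac1n\Var_m\Big(\sum_vx_v\Big)\le N .
\]
By Griffiths' inequality, $\langle x_vx_w\rangle\ge(\tanh\beta)^{d(v,w)}$. So the left-hand side diverges along $\Delta$-regular graphs of growing girth when $(\Delta-1)\tanh\beta\ge1$. Along growing boxes, its lower limit is at least the susceptibility, again by Griffiths' inequality, and this is infinite for $\beta\ge\beta_c(d)$.
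\end{proof}

\subsection{Complete analyticity}

Consider a real-valued, translation invariant, finite range potential on $Q^{\Z^d}$. Let $m_V^y$ be its Gibbs measure in a finite set $V$ with boundary condition $y$. The potential is \emph{completely analytic}, in the sense of Dobrushin and Shlosman, if there are $C,c>0$ with the following property: whenever $y$ and $y'$ differ only at $w$, the marginals of $m_V^y$ and $m_V^{y'}$ on any $A\subset V$ are within $Ce^{-c\,\mathrm{dist}(w,A)}$ in total variation.

\begin{corollary}
The potential is completely analytic if and only if there are $N$ and $\Lambda$ such that every $m_V^y$ is an $(N,\Lambda)$-contraction of a product measure.
\end{corollary}

\begin{proof}
Join two sites when they are within the range of the potential. The first two conditions of Assumption \ref{ass} then hold uniformly in $V$ and $y$. A pinning of $m_V^y$ gives a Gibbs measure in a smaller volume. So complete analyticity implies \eqref{eq:chi} uniformly, and Theorem \ref{thm:main} applies.

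Conversely, apply the first part of Proposition \ref{prop:transfer} with $\phi(s)=s\log s$. The single-site conditional laws are bounded below by $b$, so they satisfy a uniform logarithmic Sobolev inequality. We obtain the logarithmic Sobolev inequality for $m_V^y$, uniformly in $V$ and $y$. This implies complete analyticity by the theorem of Stroock and Zegarli\'nski \cite{SZ92}.
\end{proof}

\subsection{Hardcore model}\label{sec:hard}

Let $\Omega\subset\{0,1\}^V$ consist of the independent sets of $G$, and let $m(x)\propto\beta^{\sum_vx_v}$. We define $m_v^\sigma$ for all pinnings, feasible or not, as follows. Pinned sites keep their spins, free sites adjacent to a site pinned to $1$ are empty, and the other free sites carry the hardcore model on the graph they induce. Influences are defined as before.

\begin{theorem}\label{thm:hard}
If \eqref{eq:chi} holds, then $m$ is an $(N,\Lambda)$-contraction of a product measure, with constants depending only on $(\Delta,\beta,\chi)$. Condition \eqref{eq:chi} holds, with $\chi$ independent of $n$, if $(\Delta-2)\beta<1$. It also holds if $G\subset\Z^d$, $d\ge2$, and $\beta<(2d-1)^{2d-1}/(2d-2)^{2d}$.
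\end{theorem}

\begin{proof}
By disagreement percolation \cite{BM94}, $\Inf(w,v)$ is at most the sum of $(\beta/(1+\beta))^j$ over the self-avoiding paths from $w$ to $v$, where $j$ is the length of the path. These bounds are summable when $(\Delta-2)\beta<1$. In the second case, $\Inf(w,v)$ decays exponentially in $d(v,w)$ by \cite{Wei06}, which suffices on $\Z^d$.

We now adapt the construction to the constraint. The proof of Lemma \ref{lem:exp} uses only the chain rule, the Markov property and \eqref{eq:chi}, so it remains valid. Take $o=1$ and $b=\min\{(1+\beta)^{-1},\beta(1+\beta)^{-\Delta-1}\}$. In Section \ref{sec:switch}, evaluate $\bar m_v$ and $g_a$, for $a\in\dd_v$, at the pinning obtained from $x_{<v}$ by resetting the pinned neighbors of $v$ to $0$. Under this pinning both spins at $v$ have probability at least $b$, so $q_v$ again has entries at least $b/2$. Put
\[
B_v(x)=\prod_{w<v,\ d(v,w)=1}(1-x_w),\qquad q_v^\circ=\delta_0+B_v(q_v-\delta_0),
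\]
and multiply $f_a$ by $B_v$ for $a\in\dd_v$. Then \eqref{eq:chain} holds on all of $\{0,1\}^V$, with $q_v^\circ$ in place of $q_v$ in the first product. The proof of Proposition \ref{prop:poly} gives \eqref{eq:rep} with the same replacement. The vectors $H_\gamma$, still defined using $q_v$, have the same properties as before. In addition, if $\gamma$ has root $v$, then $h_\gamma=0$ wherever $B_v=0$.

Let $\widetilde B_v$ be the multilinear extension of $B_v$, evaluated at the spare ports $(w,v)$. With $P_v$ as in \eqref{eq:P}, give the gate at $v$ the vector
\[
P_v^\circ=\delta_0+\widetilde B_v(P_v-\delta_0).
\]
Since $o=1$, a port of $w$ has $\psi(0)=0$ if $X_w=1$, and $\psi(0)=1-\xi_j(Z_w)\ge0$ if $X_w=0$. Hence $0\le\widetilde B_v\le1+b/8$ and $0\le P_v^\circ(1)\le(1+b/8)(1-b/4)\le1-b/8$, so $P_v^\circ\in\mathcal P$. If an earlier neighbor of $v$ is occupied, the interval $I_1$ is empty. Thus $T$ takes values in $\Omega$ at every input.

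Spare ports satisfy (a) and (b), just as direct ports do. Replacing each port of $w$ by $\delta_{x_w}$ turns $P_v^\circ(x_v)$ into $q_v^\circ(x)(x_v)(1+\sum_\gamma A_\gamma h_\gamma)$, where the sum is over the polymers with root $v$. This gives \eqref{eq:joint} with $q_v^\circ$, and hence (C1).

In the proof of (C2), the factor $\widetilde B_v$ at most doubles the two bounds for a step, which become $L_*\epsilon$ and $\epsilon$. A step through a spare port costs at most $4L_j\epsilon\le L_*\epsilon$, and the initial perturbation is still at most $\delta/p_*$. These bounds suffice for the induction. The proof of (C3) is unchanged.
\end{proof}

\begin{remark}[Comparison with \cite{Con22,Ped23}]
The conditions $2d(1-e^{-2\beta})e^{4d\beta}\le1$ for the Ising model and $\beta\Delta\le1$ for the hardcore model, under which those papers work, lie strictly inside the ranges above. The conclusions are of different kinds. Theorem \ref{thm:main} gives no lower bound on the entropic curvature of the Glauber dynamics, and our constants, while independent of $n$, are far larger than the explicit ones obtained there.
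\end{remark}

\subsection{Related problems}

\paragraph*{Coarse curvature and contractions}
In \eqref{eq:chi}, the maximum over pinnings is taken before the sum over sites. Exchanging the two gives a weaker condition, which holds for the hardcore model throughout the tree uniqueness regime on every graph \cite{CLV20}. Our proof does not cover that case, because the weights $p_e$ are fixed before any spin is sampled. We do not know whether positive coarse curvature of the Glauber dynamics under all pinnings can replace \eqref{eq:chi}.

\paragraph*{Unbounded degrees}
The degree bound enters through $p_*$ and through the number of ports. It would be interesting to remove it, and so to include mean-field systems such as the Curie--Weiss model.

\appendix

\section{Proof of Lemma \ref{lem:count}}\label{app}

For a partially defined map $F\colon V\to V$, set
\[
W_F(a)=\zeta^{\ell(a)}\prod_{\text{unary nodes}}\frac{p_{uw}+\mathbf 1_{\{w=F(u)\}}}8 .
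\]
We claim that
\begin{equation}\label{eq:WF}
\sum_{a\in\dd_v}W_F(a)\le2\zeta\qquad\text{for all }v\text{ and }F.
\end{equation}
Argue by induction on the maximal height of the diagrams. According to whether the root has zero, one or several children, the sum is at most
\[
\zeta+\tfrac14\cdot2\zeta+\sum_{j\ge2}(2K\zeta)^j\le\tfrac32\zeta+8K^2\zeta^2=2\zeta .
\]
A diagram has fewer than $2\ell(a)$ nodes that are not unary. By the choice of $\eta$, it follows that
\begin{equation}\label{eq:wtW}
\wt(a)\le100^{-|a|}\Big(\frac{b\,p_*^2}2\Big)^{\ell(a)}W_\emptyset(a).
\end{equation}
Together with \eqref{eq:WF}, this proves the first two bounds.

Now let $\fa$ be a $k$-family with support $S$, having $|\fa|$ nodes and $\ell$ leaves in total. Define the \emph{rank} of a node to be $0$ if it is not unary, and one plus the rank of its child otherwise. For each $u\in S$, select a node of minimal rank among those labeled $u$. If it is unary, let $F(u)$ be the label of its child. Otherwise leave $F(u)$ undefined.

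The minimal rank strictly decreases along $F$, so the links $\{u,F(u)\}$ form a forest on $S$. Each component contains the label of a node that is not unary, so there are at most $2\ell$ components. Since $S$ is connected by links, the forest extends to a spanning tree $\mathsf t$ of $S$ with
\[
\prod_{e\in\mathsf t}p_e\ge p_*^{2\ell}\prod_up_{uF(u)} .
\]
Each selected unary node contributes $p_{uF(u)}/8$ to $W_\emptyset$ and at least $1/8$ to $W_F$. Using \eqref{eq:wtW} and $|\fa|\ge\max\{k,|S|\}$, we obtain
\[
\prod_{a\in\fa}\frac{2\wt(a)}b\le100^{-|\fa|}\,p_*^{2\ell}\prod_{a\in\fa}W_\emptyset(a)\le2^{-k}\,50^{-|S|}\prod_{e\in\mathsf t}p_e\prod_{a\in\fa}W_F(a).
\]
For a given $\mathsf t$ there are at most $3^{|S|}$ choices of $F$, since each link of $\mathsf t$ is either unused or oriented in one of two ways. For a given $F$, inequality \eqref{eq:WF} bounds the sum of $\prod_aW_F(a)$ over all families with roots in $S$ by $(1+2\zeta)^{|S|}\le2^{|S|}$. Summing over $\mathsf t$ gives the bound $2^{-k}(6/50)^{|S|}\tau(S)$, which implies \eqref{eq:count}.\qed

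\begin{thebibliography}{KLMP24}
\small

\bibitem[ABF87]{ABF87} M. Aizenman, D. J. Barsky and R. Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47, 1987.

\bibitem[AJ22]{AJ22} K. Anand and M. Jerrum. Perfect sampling in infinite spin systems via strong spatial mixing. \emph{SIAM J. Comput.} 51, 2022.

\bibitem[BCS16]{BCS16} I. Benjamini, G. Cohen and I. Shinkar. Bi-Lipschitz bijection between the Boolean cube and the Hamming ball. \emph{Israel J. Math.} 212, 2016.

\bibitem[BG99]{BG99} S. G. Bobkov and F. G\"otze. Discrete isoperimetric and Poincar\'e-type inequalities. \emph{Probab. Theory Related Fields} 114, 1999.

\bibitem[BM94]{BM94} J. van den Berg and C. Maes. Disagreement percolation in the study of Markov fields. \emph{Ann. Probab.} 22, 1994.

\bibitem[BS99]{BS99} J. van den Berg and J. E. Steif. On the existence and nonexistence of finitary codings for a class of random fields. \emph{Ann. Probab.} 27, 1999.

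\bibitem[Caf00]{Caf00} L. A. Caffarelli. Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.} 214, 2000.

\bibitem[CCZ26]{CCZ26} Zejia Chen, Zongchen Chen and X. Zhang. Discrete isoperimetric inequalities via curvature. arXiv:2609.24687.

\bibitem[CGT26]{CGT26} J.-R. Chazottes, S. Gallo and D. Takahashi. Finitary coding and Gaussian concentration for random fields. arXiv:2602.14618.

\bibitem[CLV20]{CLV20} Z. Chen, K. Liu and E. Vigoda. Rapid mixing of Glauber dynamics up to uniqueness via contraction. \emph{FOCS}, 2020.

\bibitem[CLV21]{CLV21} Z. Chen, K. Liu and E. Vigoda. Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion. \emph{STOC}, 2021.

\bibitem[CMS24]{CMS24} P. Caputo, F. M\"unch and J. Salez. Entropy and curvature: beyond the Peres--Tetali conjecture. arXiv:2401.17148.

\bibitem[Con22]{Con22} G. Conforti. A probabilistic approach to convex $(\phi)$-entropy decay for Markov chains. \emph{Ann. Appl. Probab.} 32, 2022.

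\bibitem[DSS23]{DSS23} J. Ding, J. Song and R. Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186, 2023.

\bibitem[ELS26]{ELS26} \emph{Exact local sampling from coupling independence}. arXiv:2612.31093.

\bibitem[EM12]{EM12} M. Erbar and J. Maas. Ricci curvature of finite Markov chains via convexity of the entropy. \emph{Arch. Ration. Mech. Anal.} 206, 2012.

\bibitem[IHV20]{IHV20} P. Ivanisvili, R. van Handel and A. Volberg. Rademacher type and Enflo type coincide. \emph{Ann. of Math.} 192, 2020.

\bibitem[KLMP24]{KLMP24} S. Kamtue, S. Liu, F. M\"unch and N. Peyerimhoff. Entropic curvature not comparable to other curvatures -- or is it? arXiv:2404.04581.

\bibitem[KP86]{KP86} R. Koteck\'y and D. Preiss. Cluster expansion for abstract polymer models. \emph{Comm. Math. Phys.} 103, 1986.

\bibitem[LO00]{LO00} R. Lata\l a and K. Oleszkiewicz. Between Sobolev and Poincar\'e. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1745, 2000.

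\bibitem[LS24]{LS24} P. L\'opez-Rivera and Y. Shenfeld. The Poisson transport map. arXiv:2407.02359.

\bibitem[MS24]{MS24} D. Mikulincer and Y. Shenfeld. The Brownian transport map. \emph{Probab. Theory Related Fields} 190, 2024.

\bibitem[Mun23]{Mun23} F. M\"unch. Ollivier curvature, isoperimetry, concentration, and log-Sobolev inequality. arXiv:2309.06493.

\bibitem[Oll09]{Oll09} Y. Ollivier. Ricci curvature of Markov chains on metric spaces. \emph{J. Funct. Anal.} 256, 2009.

\bibitem[Ped23]{Ped23} F. Pedrotti. Contractive coupling rates and curvature lower bounds for Markov chains. arXiv preprint, 2023.

\bibitem[PMS26]{PMS26} \emph{Perfect marginal sampling throughout strict tree uniqueness}. arXiv:2612.19537.

\bibitem[Sim80]{Sim80} B. Simon. Correlation inequalities and the decay of correlations in ferromagnets. \emph{Comm. Math. Phys.} 77, 1980.

\bibitem[Spi20]{Spi20} Y. Spinka. Finitary coding for the sub-critical Ising model with finite expected coding volume. \emph{Electron. J. Probab.} 25, 2020.

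\bibitem[SZ92]{SZ92} D. W. Stroock and B. Zegarli\'nski. The logarithmic Sobolev inequality for discrete spin systems on a lattice. \emph{Comm. Math. Phys.} 149, 1992.

\bibitem[Wei06]{Wei06} D. Weitz. Counting independent sets up to the tree threshold. \emph{STOC}, 2006.

\bibitem[Zeg01]{Zeg01} B. Zegarli\'nski. Isoperimetry for Gibbs measures. \emph{Ann. Probab.} 29, 2001.

\end{thebibliography}
\end{document}
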